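\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Polarized self-coverings of normal singularities\\ and Siegel domains}
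\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We classify the finite endomorphisms of normal complex germs which are polarized and are coverings in the orbifold sense. Nothing is assumed about the singular locus or the canonical divisor. Outside a totally invariant analytic subset, the germ is shown to be a cusp of the quotient of a Siegel domain by a discrete affine group, and the endomorphism is shown to be affine. Both hypotheses are automatic for a non-invertible finite endomorphism of a $\QQ$-Gorenstein germ whose only non-klt point is the origin.
\end{abstract}

\section{Introduction}

The problem of classifying the normal singularities which carry a non-invertible finite endomorphism comes from complex dynamics and from the study of self-maps of projective varieties.

For surfaces it was solved by Wahl \cite{Wahl}, see also Favre \cite{Fav}. In higher dimension the known results restrict the type of the singularity. Boucksom, de Fernex and Favre \cite{BdFF} proved that an isolated $\QQ$-Gorenstein singularity with such an endomorphism is log canonical, and is klt unless the map is \'etale in codimension one. Zhang \cite{Zh} removed the $\QQ$-Gorenstein hypothesis in the \'etale case. Log canonicity at non-isolated singularities is studied by Broustet and H\"oring \cite{BH} and by Yoshikawa \cite{Yos}, and higher Du Bois properties are obtained in \cite{DB}. Examples, among them cones and the cusps of Tsuchihashi \cite{Tsu}, are collected in \cite{BdFF}. The introduction of that paper leaves a precise classification in dimension greater than two open. It also points out that applications need results on singularities which are not isolated.

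We solve the classification problem for maps which are \emph{polarized}, meaning that they contract at the same rate in all directions, and are \emph{orbifold coverings}. Every map which is \'etale in codimension one is an orbifold covering, and so are many ramified maps. The dimension and the singular locus are arbitrary. Our main result, Theorem~\ref{main}, says that such a germ is, outside a totally invariant analytic subset, a cusp of the quotient of a Siegel domain by a discrete affine group, and that the map is affine.

In dimension one this is B\"ottcher's theorem. In higher dimension the class contains power maps of toric germs, homogeneous lifts of Latt\`es maps, and the dilations at the deepest point of the Satake compactification of the moduli space of abelian varieties. The closest earlier results of this kind are global. They are the description of the rational maps with parabolic orbifold \cite{DH} and the theorem of Moraga, Y\'a\~nez and Yeong \cite{MYY} on polarized endomorphisms of log Calabi--Yau pairs. Our theorem does not cover maps which contract at several different rates, see Remark~\ref{limits}.

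Section~\ref{basic} contains the definitions and constructs a Green function. In Section~\ref{groups} we form the locally compact group generated by the branches of the correspondences $f^{-k}\circ f^k$. Groups of such branches are familiar from the theory of expanding maps \cite{Shub}. The endomorphism induces an automorphism of our group, and its degree is the modulus of that automorphism on the identity component (Proposition~\ref{carrier}). Comparing this modulus with the rate of contraction shows that the identity component is a Heisenberg group (Proposition~\ref{heis}). For Latt\`es maps, Heisenberg symmetry of the Green function goes back to Berteloot and Loeb \cite{BL}. The Siegel domain is constructed in Section~\ref{unif}. Section~\ref{auto} removes both hypotheses on the map when the non-klt locus is a point.

Throughout, $(X,0)$ is a germ of a normal complex space of dimension $n\geq1$, with maximal ideal $\fm$. It is embedded in an affine space with norm $|\cdot|$. The map $f\colon(X,0)\to(X,0)$ is finite and holomorphic, of degree $d$. A set $Z$ is totally invariant if $f^{-1}(Z)=Z$. We abbreviate plurisubharmonic to psh, and refer to \cite{Bed,Dem} for psh functions and the Monge--Amp\`ere operator on normal spaces.

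\section{Basic facts about polarized germs}\label{basic}

\begin{definition}\label{defs}
(1) The map $f$ is \textbf{polarized} with factor $\lambda>1$ if there is $a\geq1$ such that, for every $k\geq1$,
\[
a\lambda^k\log|x|-O(1)\leq\log|f^k(x)|\leq a^{-1}\lambda^k\log|x|+O(1)\qquad\text{as }x\to0 .
\]
The terms $O(1)$ may depend on $k$.

(2) A \textbf{weight} assigns to each prime divisor $P$ of $(X,0)$ an element $\nu(P)$ of $\{1,2,\dots,\infty\}$, equal to $1$ for all but finitely many $P$. The map $f$ is an \textbf{orbifold covering} if there is a weight such that
\[
\nu(f(P))=e_P\,\nu(P)\qquad\text{for all }P,
\]
where $e_P$ is the ramification index of $f$ along $P$.
\end{definition}

The weight $\nu=1$ corresponds to maps which are \'etale in codimension one.

\begin{definition}\label{siegel}
Let $\fz\neq0$ be a real vector space and $C\subset\fz$ an open convex cone containing no line. Let $W$ be a complex vector space, possibly zero. Let $H\colon W\times W\to\fz_\CC$ be a Hermitian map with $H(w,w)\in\ol C\setminus\{0\}$ for $w\neq0$. The \textbf{Siegel domain} defined by these data is
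\[
\cD=\{(z,w)\in\fz_\CC\times W\colon y(z,w)\in C\},\qquad y(z,w):=\operatorname{Im}z-H(w,w).
\]
Its \textbf{Heisenberg group} consists of the maps
\begin{equation}\label{heisaction}
(z,w)\mapsto\bigl(z+u+2iH(w,c)+iH(c,c),\;w+c\bigr),\qquad u\in\fz,\ c\in W .
\end{equation}
This group acts simply transitively on each fibre of $y$.
\end{definition}

\begin{example}
These examples are not used in the proofs.

(1) The $m$-th power map of an affine toric variety, at a torus fixed point, is a polarized orbifold covering. The boundary divisors have weight $\infty$. Here $W=0$ and $C$ is polyhedral.

(2) Multiplication by $m$ on an abelian variety induces a polarized orbifold covering of the cone defined by a symmetric ample line bundle. Here $\lambda=m^2$ and $\cD$ is biholomorphic to a ball.

(3) Near its deepest point, the Satake compactification is built from the quotient of the Siegel upper half space by $\operatorname{Sym}_g(\ZZ)\rtimes GL_g(\ZZ)$. Multiplying period matrices by $m$ induces a polarized orbifold covering. For $g\geq3$ the singularity is not isolated.
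\end{example}

The multiplicity of the ideal generated by $(f^k)^*\fm$ is $d^k$ times that of $\fm$. Multiplicities are monotone with respect to integral closures. Hence
\begin{equation}\label{mult}
s\log|x|-O(1)\leq\log|f^k(x)|\leq s'\log|x|+O(1)\quad\Longrightarrow\quad s'^{\,n}\leq d^k\leq s^n
\end{equation}
for $s,s'>0$. In particular a polarized map has degree $d=\lambda^n$.

Choose a general linear projection $p\colon X\to\CC^n$, so that $|p(x)|$ is comparable to $|x|$. Put
\[
\ell:=\log|p|,\qquad X_t:=\{\ell<-t\}.
\]
After rescaling $p$, we may assume that it is a finite map from $X_0$ onto the unit ball and that $p^{-1}(0)=\{0\}$. The sets $X_t$ are then connected.

The estimates in Definition~\ref{defs} are not uniform in $k$. The next result makes them so.

\begin{proposition}\label{green}
If $f$ is polarized, then there are $b\geq1$ and a psh function $g$ near $0$ such that
\[
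b\,\ell\leq g\leq\ell/b\qquad\text{and}\qquad g\circ f=\lambda g .
\]
\end{proposition}

\begin{proof}
For a finite map $F$, write $F_\vee\phi(x')=\max\{\phi(x)\colon F(x)=x'\}$. This operation preserves the class of psh functions $\phi$ for which $e^\phi$ is continuous. Consider the germs
\[
\psi_{j,k}:=\lambda^{j-k}\,(f^j_\vee\ell)\circ f^k\qquad(j,k\geq0).
\]
The operations $\phi\mapsto\lambda^{-1}\phi\circ f$ and $\phi\mapsto\lambda f_\vee\phi$ map this family into itself. Polarization gives $\psi_{j,k}\leq a^{-2}\ell+O(1)$ for each pair $j,k$.

Let $\mathcal P$ be the set of psh functions $\phi$ on $X_0$ such that $e^\phi$ is continuous, $\ell\leq\phi\leq0$, and $\phi$ is bounded above near $0$ by a constant plus the maximum of finitely many $\psi_{j,k}$. It contains $\ell$. Put $\Psi=\sup\mathcal P$. For $\phi\in\mathcal P$, the Schwarz lemma for $p_\vee\phi$ on lines through the origin gives $\phi\leq a^{-2}\ell$. Thus
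\begin{equation}\label{Psi}
\ell\leq\Psi\leq a^{-2}\ell .
\end{equation}

Fix $t>0$ so large that both operations send functions on $X_0$ to functions defined near $\ol{X_t}$. Let $\phi\in\mathcal P$, and let $\phi'$ be $\lambda^{-1}\phi\circ f$ or $\lambda f_\vee\phi$. Then $\max(\phi'-t-1,\ell)$ equals $\ell$ near $\partial X_t$. Its extension by $\ell$ belongs to $\mathcal P$. Hence $\phi'\leq\Psi+t+1$ on $X_t$. Taking suprema, we obtain
\[
\Psi(f(x))\leq\lambda\Psi(x)+\lambda(t+1),\qquad \lambda\Psi(x)\leq\Psi(f(x))+t+1
\]
whenever $x$ and $f(x)$ lie in $X_t$.

So $\Psi\circ f-\lambda\Psi$ is bounded on a punctured neighbourhood of $0$. For large $s$ the neighbourhood $\{\Psi<-s\}$ is therefore mapped into itself. On it, $\lambda^{-k}\Psi\circ f^k-\Psi$ is bounded independently of $k$. By \eqref{Psi}, the functions $u_k=\lambda^{-k}\ell\circ f^k$ satisfy $b\ell\leq u_k\leq\ell/b$ on a fixed neighbourhood of $0$, for a fixed $b$.

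Let $g$ be the decreasing limit of the upper semicontinuous regularizations of $\sup_{j\geq k}u_j$. It is psh and has the same bounds. Since $f$ is open and $u_k\circ f=\lambda u_{k+1}$, we have $g\circ f=\lambda g$.
\end{proof}

For large $t$, let $B_t$ be the component of $\{g<-t\}$ which contains $0$. Then
\begin{equation}\label{balls}
X_{bt}\subset B_t\subset X_{t/b},\qquad f^{-1}(B_{\lambda t})=B_t .
\end{equation}
The last equality holds because every component of $f^{-1}(B_{\lambda t})$ maps onto $B_{\lambda t}$, and so contains $0$. Thus $f\colon B_t\to B_{\lambda t}$ is proper of degree $d$.

\section{Self-coverings and their symmetry groups}\label{groups}

In this section and the next, $f$ is a polarized orbifold covering with weight $\nu$.

\subsection{The uniformizing space}

Let $Z_0$ be the union of $\{0\}$ and the divisors of weight $\infty$. It is totally invariant. Let $Z_1$ be the union of $Z_0$, the singular locus of $X$, and the singular locus of the union of the divisors of weight greater than $1$. For a small connected neighbourhood $V$ of $0$, the weight makes $V\setminus Z_1$ into a connected orbifold $V^\circ$.

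By the local conic structure of analytic sets, inclusions between small balls $V\subset X$ induce isomorphisms of the orbifold fundamental groups $\pi_1(V^\circ)$. Call this group $\Gamma$. It is finitely generated. Fix one such ball $V$.

Let $Z$ be the union of $Z_0$ and the set of points whose local orbifold fundamental group has infinite image in $\Gamma$. This is a closed union of strata of a Whitney stratification. It is therefore analytic, and $Z_0\subset Z\subset Z_1$. By the Grauert--Remmert extension theorem, the universal orbifold cover of $V^\circ$ extends to a map
\[
\theta\colon\widetilde V\to V\setminus Z
\]
with $\widetilde V$ normal. The group $\Gamma$ acts faithfully and properly discontinuously on $\widetilde V$, and $\theta$ is the quotient map. The preimage of a connected neighbourhood of $0$ is connected. The preimage of a small ball is simply connected, because it is normal and the complement of a proper analytic subset in it is simply connected.

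\begin{lemma}\label{lift}
The map $f$ induces an injective endomorphism $\varphi$ of $\Gamma$ whose image has index $d$. The set $Z$ is totally invariant. For a small ball $V_1$, the map $f$ lifts to a biholomorphism $\tau\colon\theta^{-1}(f^{-1}V_1)\to\theta^{-1}(V_1)$ with $\tau\gamma=\varphi(\gamma)\tau$.
\end{lemma}

\begin{proof}
Put $V_2=f^{-1}(V_1)$. By purity of the branch locus and the condition on $\nu$, the map $V_2\setminus f^{-1}(Z_1)\to V_1^\circ$ is a covering of orbifolds of degree $d$. Its source is obtained from $V_2^\circ$ by removing a set of codimension at least two. This does not change the fundamental group. So $f$ embeds $\pi_1(V_2^\circ)$ in $\Gamma$ with index $d$.

Choose balls $V_1'\subset V_1$ and $V'$ with $f^{-1}(V_1')\subset V'\subset V_2\subset V$. The inclusion $f^{-1}(V_1')\subset V_2$ induces an isomorphism of fundamental groups, because $V_1'\subset V_1$ does. So does $V'\subset V$. Hence all three inclusions in the chain do. This identifies $\pi_1(V_2^\circ)$ with $\Gamma$ and defines $\varphi$.

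The local group at a point $x$ is mapped onto a subgroup of finite index in the local group at $f(x)$. Since $\varphi$ is injective, $Z$ is totally invariant. Finally, $f$ lifts to an isomorphism of universal covers, and this extends to their normal completions.
\end{proof}

Fix a large $T$, and fix $T'>T$ with $\ol{B_{T'}}\subset B_T$. For $t\geq T$ put $\Omega_t=\theta^{-1}(B_t)$. Then $\tau$ maps $\Omega_t$ isomorphically onto $\Omega_{\lambda t}$. Let
\[
\Omega=\bigcup_{k\geq0}\tau^{-k}\Omega_T
\]
be the direct limit of copies of $\Omega_T$ under the open embedding $\tau$. It is a connected normal complex space, and $\tau$ is an automorphism of it. A power of $\tau$ moves any compact set into the preimage of a small ball, so $\Omega$ is simply connected.

The rule $\tau\gamma=\varphi(\gamma)\tau$ extends the action of $\Gamma$ to $\Omega$. The rule $h\circ\tau=\lambda h$ extends the function $h=-g\circ\theta$ to a $\Gamma$-invariant function $h\colon\Omega\to(0,\infty)$. The function $-h$ is psh, and $\Omega_t$ is a component of $\{h>t\}$.

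The groups $\Gamma_k=\tau^{-k}\Gamma\tau^k$ increase with $k$. They preserve $h$ and each $\Omega_t$. The orbits of $\Gamma_k$ in $\Omega_T$ are the fibres of $f^k\circ\theta$.

\subsection{The degree as a modulus}

The space $\Omega_T$ is Kobayashi hyperbolic. Indeed, $\theta$ maps it to a bounded set, and each point of the image has a neighbourhood whose preimage is a disjoint union of hyperbolic spaces. Hence $\Aut(\Omega_T)$ is a Lie group acting properly, see \cite[\S\S3.2, 5.4]{Kob}. Define
\[
G:=\ol{\textstyle\bigcup_k\Gamma_k}\subset\Aut(\Omega_T).
\]
Semicontinuity of $h$, applied to an element of $G$ and to its inverse, shows that $G$ preserves $h$. It therefore preserves each $\Omega_t$. By properness, restriction identifies $G$ with the closure of $\bigcup_k\Gamma_k$ in $\Aut(\Omega_{\lambda T})$. Thus conjugation by $\tau$ is an automorphism of $G$. It extends $\varphi$ and will be denoted by the same letter. It follows that $G$ acts properly on all of $\Omega$.

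\begin{lemma}\label{lattice}
The group $\Gamma$ is a lattice in $G$.
\end{lemma}

\begin{proof}
Choose $t$ with $\ol{X_t}\subset B_T$, and choose $s>bt$. Put $u=\max(g,-s)$ and $\mu=(dd^cu)^n$. The measure $\mu$ is finite on $B_T$ and does not charge proper analytic subsets. We have $u(0)=-s$, while $u\geq b\ell$ and $b\ell=-bt$ on $\partial X_t$. So $\mu(X_t)>0$ by the comparison principle.

The lift of $\mu$ to $\Omega_T$ is $\widetilde\mu=(dd^c\max(-h,-s))^n$, which is $G$-invariant. Choose a compact set $K$ with $\widetilde\mu(K)>0$. The set $Q=\{\sigma\in G\colon\sigma K\cap K\neq\emptyset\}$ is compact. Let $m$ be a left Haar measure on $G$. Let $\mathcal F$ and $\mathcal F'$ be Borel fundamental domains for $\Gamma$ in $G$ and in $\Omega_T$. Integrate the $\Gamma$-invariant function $(\sigma,x)\mapsto1_K(\sigma^{-1}x)$ over $\mathcal F\times\Omega_T$ and over $G\times\mathcal F'$. This gives
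\[
m(\mathcal F)\,\widetilde\mu(K)=\int_{\mathcal F'}m\{\sigma\colon\sigma^{-1}x\in K\}\,d\widetilde\mu(x)\leq m(Q)\,\mu(B_T).
\]
So $m(\mathcal F)$ is finite. Right translates of $\mathcal F$ are again fundamental domains. Hence $G$ is unimodular and $\Gamma$ is a lattice.
\end{proof}

Let $N$ be the identity component of $G$, with Lie algebra $\fn$. Put $L=\Gamma\cap N$ and $\Lambda=\Gamma/L$.

\begin{proposition}\label{carrier}
We have $G=\Gamma N$, and $\varphi$ induces an automorphism of $\Lambda$. The group $N$ is nilpotent, $L$ is a cocompact lattice in it, and $\bigcup_k\varphi^{-k}(L)$ is dense in it. Moreover
\[
|\det(\varphi|\fn)|=[L:\varphi(L)]=d .
\]
\end{proposition}

\begin{proof}
The open subgroup $\Gamma N$ has finite index by Lemma~\ref{lattice}. The automorphism $\varphi$ maps it into itself, and hence onto itself. So it contains every $\Gamma_k$ and equals $G$. Thus $\Lambda=G/N$, and $\varphi$ is bijective on this group. It follows that $[L:\varphi(L)]=[\Gamma:\varphi(\Gamma)]=d$. Since $N$ is open, $L$ is a lattice in $N$ and the groups $\varphi^{-k}(L)=\Gamma_k\cap N$ have dense union. Comparing covolumes gives the formula for the determinant.

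By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem~8.16]{Rag}, there is an identity neighbourhood $O\subset N$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. The groups generated by the sets $\varphi^{-k}(L)\cap O$ therefore have class at most $\dim N$. They increase with $k$ and have dense union. So $N$ is nilpotent, and its lattices are cocompact.
\end{proof}

\subsection{Slopes}

We use Malcev's theory of lattices in nilpotent groups \cite[Chapter~II]{Rag}. The preimage of $L$ in the universal cover of $N$ defines a rational structure on $\fn$. The automorphism $\varphi$ maps a $\ZZ$-form of $\fn$ into itself, so its eigenvalues are algebraic integers.

Define the \textbf{slope} of a non-zero algebraic number to be the mean of $\log_\lambda|\cdot|$ over its conjugates. Slopes add under multiplication. An algebraic integer has slope at least $0$, with equality exactly for units. Let $\fn_s$ be the rational subspace belonging to the eigenvalues of slope $s$. Then
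\begin{equation}\label{grading}
\fn=\bigoplus_s\fn_s,\qquad[\fn_s,\fn_{s'}]\subset\fn_{s+s'},\qquad\sum_s s\dim\fn_s=n .
\end{equation}
The last equation restates $|\det(\varphi|\fn)|=\lambda^n$.

\begin{lemma}\label{positive}
All slopes are positive. The group $N$ is simply connected and acts freely on $\Omega$.
\end{lemma}

\begin{proof}
Divide the universal cover of $N$ by the rational normal subgroup with Lie algebra $\bigoplus_{s>0}\fn_s$. On the quotient $\varphi$ has determinant $\pm1$. So the lattices $\varphi^{-k}(L)$ all have the same discrete image there. This image is dense, whence $\fn_0=0$.

The fundamental group of $N$ is a lattice in a subspace of $\fn$, and $\varphi$ maps it onto itself. The eigenvalues on that subspace are units, so the subspace is zero. Hence $N$ has no non-trivial compact subgroup, and its proper action is free.
\end{proof}

The next lemma rests on the fact that a bounded holomorphic function with a short period is nearly constant.

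\begin{lemma}\label{atmostone}
All slopes are at most $1$.
\end{lemma}

\begin{proof}
Let $s$ be the largest slope. Then $\fn_s$ is central and rational. The lattice $\fn_s\cap\log\varphi^{-k}(L)$ has covolume proportional to $\lambda^{-ks\dim\fn_s}$. By Minkowski's theorem there are unit vectors $\xi_k\in\fn_s$ and positive numbers $\epsilon_k=O(\lambda^{-ks})$ with $\exp(\epsilon_k\xi_k)\in\Gamma_k$.

The maps $P_k=p\circ f^k\circ\theta$ on $\Omega_T$ are $\Gamma_k$-invariant and bounded by $1$. Choose a small closed coordinate ball $K\subset\Omega_T$ near which $\theta$ is an isomorphism onto a smooth open set. There is $t_0>0$ such that the holomorphic flows of all unit vectors in $\fn$ are defined on $K$ for complex times $|t|\leq2t_0$.

For $x\in K$, the value of $P_k$ along the flow of $\xi_k$ through $x$ is a bounded holomorphic function of $t$ with period $\epsilon_k$. For large $k$ it extends periodically to the strip $|\operatorname{Im}t|\leq t_0$. Its Fourier expansion shows that its derivative at $0$ is $O(\epsilon_k^{-1}e^{-2\pi t_0/\epsilon_k})$. The vector fields $\xi_k$ are bounded away from zero on $K$, and all first derivatives of $P_k$ are uniformly bounded there. Consequently the forms
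\[
\eta_k=(p\circ f^k)^*(dz_1\wedge\dots\wedge dz_n)
\]
are $O(e^{-c\lambda^{ks}})$ on $\theta(K)$, for some $c>0$.

Pull these forms back to a resolution of $B_T$, which is a connected manifold. They are locally uniformly bounded there by Cauchy's estimates. Apply the three circles theorem along finitely many chains of balls. It shows that they are $O(e^{-c'\lambda^{ks}})$ over $\ol{B_{T'}}$, for some $c'>0$.

On the other hand, $p\circ f^k(B_{T'})$ contains the ball of radius $e^{-bT'\lambda^k}$, by \eqref{balls}. So $\int_{B_{T'}}|\eta_k|^2$ is at least a constant times $e^{-2nbT'\lambda^k}$. Comparing the two estimates gives $s\leq1$.
\end{proof}

\subsection{The Heisenberg structure}

For a holomorphic function $F$ on $B_T$, possibly vector valued, put
\[
\rho_F(x)=\int_{L\backslash N}|F(\theta(\sigma x))|^2\,d\sigma\qquad(x\in\Omega_T),
\]
where $d\sigma$ is the invariant probability measure. This function is psh and $G$-invariant. We write $\rho$ for it when $F$ is the embedding of $X$.

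\begin{proposition}\label{heis}
\begin{enumerate}
\item[(1)] The space $\Omega_T$ has no proper non-empty $N$-invariant analytic subset. In particular $\Omega$ is smooth.
\item[(2)] At every point, the vector fields in $\fn$ span the tangent space over $\CC$. The function $\rho$ is strictly psh.
\item[(3)] Put $\fz=\fn_1$. Let $\fq\subset\fn_\CC$ consist of the elements whose holomorphic vector field vanishes at a given point. Then $\fz$ is the centre of $\fn$, and
\[
[\fn,\fn]\subset\fz,\qquad\fn_\CC=\fz_\CC\oplus\fq\oplus\ol\fq,\qquad[\fq,\fq]=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Y$ be an irreducible component of a non-empty invariant analytic set. It is invariant, since $N$ is connected. The map $\theta$ has discrete fibres, so its restriction to $Y$ is an immersion at a general smooth point $x$. Hence $\rho|_Y$ is strictly psh at $x$.

Identify $\fn$ with the tangent space to the orbit of $x$, and let $J$ be the complex structure on $T_xY$. Put $\fh=\fn\cap J\fn$ and $c=\dim_\CC\fh$. The complex span of $\fn$ has dimension $\dim\fn-c$.

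The form $d^c\rho$ restricts to a left invariant form $\beta\in\fn^*$ on the orbit. So $\omega=dd^c\rho$ satisfies
\[
\omega(\xi,\xi')=-\beta([\xi,\xi'])\qquad(\xi,\xi'\in\fn).
\]
This form is non-degenerate on $\fh$, so it has rank at least $2c$ on $\fn$.

Choose a basis of $\fn$ consisting of vectors $e_i\in\fn_{s_i}$. Since $\omega^c\neq0$, there are $c$ disjoint pairs $\{i,j\}$ with $\omega(e_i,e_j)\neq0$. For each of them $[e_i,e_j]\neq0$, so $s_i+s_j\leq1$ by Lemma~\ref{atmostone}. Each of the other $\dim\fn-2c$ basis vectors has slope at most $1$. By \eqref{grading},
\begin{equation}\label{count}
n=\sum_is_i\leq c+(\dim\fn-2c)=\dim\fn-c\leq\dim Y\leq n .
\end{equation}
Thus $Y=\Omega_T$. The singular locus is invariant, so it is empty.

(2) By \eqref{count}, $\fn$ spans the tangent space at a general point. The set where it fails to do so is analytic and invariant, hence empty. The set of points on whose entire orbit $\theta$ fails to be an immersion is empty for the same reason. So $\rho$ is strictly psh on $\Omega_T$.

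(3) Using $\tau$, we may assume that the given point lies in $\Omega_T$. The computation in (1) now applies there, and equality holds in \eqref{count}. So the unpaired basis vectors have slope $1$. The paired ones have smaller slope by Lemma~\ref{positive}. Hence $\dim\fz=\dim\fn-2c$.

The space $\fz$ is central by Lemma~\ref{atmostone}. The centre lies in the kernel of $\omega|_\fn$, so it meets $\fh$ trivially. Therefore $\fz$ is the centre and $\fn=\fz\oplus\fh$. Also $\fh_\CC=\fq\oplus\ol\fq$.

Since $\fq$ is a subalgebra, it defines an integrable left invariant complex structure on $N/\exp\fz$. The form $\omega$ descends to a left invariant K\"ahler form for this structure. A compact K\"ahler nilmanifold is a torus \cite{BG}, so $\fn/\fz$ is abelian. Finally $[\fq,\fq]\subset\fq\cap\fz_\CC=0$.
\end{proof}

\section{The uniformization Theorem}\label{unif}

We first put affine coordinates on $\Omega$, and then show that they identify $\Omega$ with a Siegel domain.

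Fix a base point and let $\fq$ be as in Proposition~\ref{heis}. Put $W=\ol\fq$ and $H(w,w')=\frac i2[w,\ol{w'}]$. Let $N_\CC$ be the simply connected group with Lie algebra $\fn_\CC$. The map $(z,w)\mapsto\exp(z+w)\exp\fq$ identifies $\fz_\CC\times W$ with $N_\CC/\exp\fq$. In these coordinates the element $\exp(u+c+\ol c)$ of $N$ acts by \eqref{heisaction}.

The Lie algebra $\fn_\CC$ acts infinitesimally transitively on the simply connected manifold $\Omega$. So there is a developing map
\[
D\colon\Omega\to\fz_\CC\times W .
\]
It is a local biholomorphism which intertwines the two actions of $\fn_\CC$, and hence those of $N$.

The isotropy algebras at different points are conjugate. So the ideal $\fz_\CC+\fq$ does not depend on the base point. An automorphism of $\Omega$ which normalizes $N$ therefore preserves this ideal, and also its complex conjugate $\fz_\CC+W$. The latter acts as the space of all constant vector fields. It follows that \emph{$\Gamma$ and $\tau$ act by affine maps in the coordinates $D$}.

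Put $M=N\backslash\Omega$ and $M_t=N\backslash\Omega_t$. The map $y\circ D$ induces a local diffeomorphism
\[
\delta\colon M\to\fz,
\]
and $D$ maps each orbit of $N$ bijectively onto a fibre of $y$. The group $\Lambda$ and the map $\tau$ act on $M$. They act compatibly on $\fz$ by affine maps, whose linear parts are given by conjugation on the centre of $N$. The linear parts of $\Lambda$ preserve the lattice $L_\fz=\fz\cap\log L$, and hence volume. The linear part $A=\varphi|\fz$ of $\tau$ maps $L_\fz$ into itself.

By Lemma~\ref{positive}, the number $1$ is not an eigenvalue of $\varphi$ on $\fz$ or on $\fn/\fz\cong W$. So the affine map $\tau$ has a unique fixed point in $\fz_\CC\times W$. Compose $D$ with a translation by an element of $i\fz$ and with an element of $N$, so as to move this point to the origin. From now on $\tau$ is linear.

\begin{proposition}\label{levi}
The group $\Lambda$ acts linearly on $\fz$. Let $\Gamma_{\mathrm{lin}}$ be the group of elements of $\Gamma$ which act linearly on $\fz_\CC\times W$. Then $\varphi(\Gamma_{\mathrm{lin}})=\Gamma_{\mathrm{lin}}$, and $L\rtimes\Gamma_{\mathrm{lin}}$ has finite index in $\Gamma$.
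\end{proposition}

\begin{proof}
We use the following argument three times. Let $E$ be $\fz$ or $W$, or the quotient of one of these by the lattice which $L$ defines in it. Let $\Lambda'$ be a subgroup of finite index in $\Lambda$ with $\varphi(\Lambda')=\Lambda'$. Suppose that $\Lambda'$ acts affinely on $E$, with linear parts preserving that lattice, and that $\varphi(\gamma\cdot0)=\varphi(\gamma)\cdot0$.

The subgroup $Q\subset E$ generated by the orbit of $0$ satisfies $\varphi(Q)=Q$. It is finitely generated, because it lies in the module over the ring of integer matrices spanned by the translation parts of finitely many generators of $\Lambda'$. The eigenvalues of $\varphi$ on $Q\otimes\QQ$ are therefore units. They are also roots of the characteristic polynomial of $\varphi|\fn$, since this polynomial annihilates $E$. By Lemma~\ref{positive}, $Q$ is finite.

For $E=\fz$ this shows that $\Lambda$ acts linearly on $\fz$. In particular $\Gamma$ preserves $\{y=0\}$. For the torus covered by $W$ it shows that the stabilizer $\Lambda'$ of $0$ has finite index. The automorphism $\varphi$ maps $\Lambda'$ into itself, and hence onto itself.

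The elements of $\Lambda'$ have lifts to $\Gamma$ which preserve $\{w=0\}$, and these are unique modulo $\exp L_\fz$. So $\Lambda'$ acts on the torus $\{w=0,\ y=0\}/L_\fz$. The stabilizer of $0$ again has finite index and is mapped onto itself by $\varphi$. This stabilizer is the isomorphic image of $\Gamma_{\mathrm{lin}}$.
\end{proof}

A psh function of $z$ which depends only on $\operatorname{Im}z$ is convex. So $h$ defines a continuous function on $M$ which is locally concave in the coordinates $\delta$.

To control $M$ globally we use Fourier series. Put
\[
L^*=\{\chi\in\fz^*\colon\chi(L_\fz)\subset4\pi\ZZ\}.
\]
Let $F$ be holomorphic on $B_T$. Decompose $F\circ\theta$ under the torus $\fz/L_\fz$ into $L$-invariant holomorphic components $F_\chi$, where $\chi\in L^*$ and $F_\chi(\exp(u)x)=e^{i\chi(u)/2}F_\chi(x)$. This identity persists for the local flows of small $u\in\fz_\CC$, and these flows commute with $N$. Since $M_T$ is connected, the mean of $|F_\chi|^2$ over $L\backslash N$ equals $a_\chi e^{-\chi\circ\delta}$ for a constant $a_\chi\geq0$. By Parseval's formula,
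\begin{equation}\label{fourier}
\rho_F=\sum_{\chi\in L^*}a_\chi e^{-\chi\circ\delta}\qquad\text{on }M_T .
\end{equation}
Each term is psh on $\Omega_T$. The coefficients are constant on orbits of $\Lambda$, because $\Lambda$ acts linearly.

Let $\Sigma$ be the set of $\chi$ which occur in the expansion of $\rho$. It spans $\fz^*$, since otherwise $\theta$ would be constant along a one-parameter group. Since $\rho$ is bounded, each $\chi\in\Sigma$ is bounded below on $\delta(M_T)$. So \emph{$\delta(M_T)$ lies in a translate of a simplicial cone}.

The level sets of $h$ need not be compact modulo $\Gamma$, because $Z$ may have positive dimension. The next lemma takes the place of compactness.

\begin{lemma}\label{radius}
For each bounded set $S\subset\fz$ there is $\epsilon>0$ with the following property. Every $x\in M_{T'}$ with $\delta(x)\in S$ has a neighbourhood which $\delta$ maps diffeomorphically onto the ball of radius $\epsilon$ about $\delta(x)$.
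\end{lemma}

\begin{proof}
As $T$ is large, there is a non-zero holomorphic function $F$ on $B_T$ which vanishes on $Z$. A single non-zero term of \eqref{fourier} gives $c>0$ such that $\rho_F(x)\geq c$ for all the points $x$ in question. So the orbit $x$ contains a point which lies over the set
\[
\ol{B_{T'}}\cap\{|F|^2\geq c\}.
\]
This is a compact subset of $B_T\setminus Z$. Hence $x\in\Lambda K$ for a fixed compact set $K\subset M_T$.

The points of $K$ have neighbourhoods in $M_T$ which are mapped diffeomorphically onto balls of a fixed radius. Since $\Lambda$ preserves volume, $x$ has a neighbourhood in $M_T$ which is mapped diffeomorphically onto an ellipsoid of a fixed volume, centred at $\delta(x)$. This ellipsoid lies in a fixed translate of a simplicial cone and has its centre in $S$. Its diameter is therefore bounded, and so its shortest axis is bounded below.
\end{proof}

\begin{lemma}\label{convex}
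The map $\delta$ is a diffeomorphism onto a convex open set $C$. For $t\geq T$ it maps $M_t$ onto $C_t:=\{h>t\}$. The closure of $C_{T'}$ in $\fz$ is contained in $C$.
\end{lemma}

\begin{proof}
Call a path in $M$ a segment if $\delta$ maps it affinely to $\fz$. Any two points are joined by a chain of segments. So for the first claim it suffices to show that, given segments from $x$ to $x_0$ and from $x_0$ to $x_1$, there is a segment from $x$ to $x_1$. After applying a power of $\tau$, both given segments lie in $M_{T'}$.

Parametrize the second segment as $x_s$, with $0\leq s\leq1$. The set of $s$ for which $x$ is joined to $x_s$ by a segment is open and contains $0$. By concavity, $h>T'$ along each of these segments, so they lie in $M_{T'}$. By Lemma~\ref{radius}, $\delta$ has an inverse on the $\epsilon$-neighbourhood of the image of each of them, with $\epsilon$ independent of $s$. So the set is also closed, and the first claim follows.

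Now $h$ is concave on $C$. So $\{h>t\}$ is connected, and it equals $M_t$. The last claim follows from Lemma~\ref{radius}.
\end{proof}

Thus $D$ identifies $\Omega$ with $\{y\in C\}$.

\begin{lemma}\label{cone}
The set $C$ is a cone containing no line, and $H(w,w)\in\ol C\setminus\{0\}$ for $w\neq0$.
\end{lemma}

\begin{proof}
Write $\Sigma$ as an increasing union of sets $\Sigma_j$, each consisting of finitely many orbits of $\Lambda$. Let $\rho_j$ be the corresponding partial sums of the series for $\rho$. The functions $\rho-\rho_j$ are bounded, psh and $\Gamma$-invariant. They descend to $B_T\setminus Z$ and extend to psh functions on $B_T$. They decrease to a psh function which vanishes off $Z$, and hence everywhere. By Dini's theorem for upper semicontinuous functions, the convergence is uniform on $\ol{B_{T'}}$.

By Proposition~\ref{green}, $\rho$ is bounded away from zero on $\{h=2T'\}$. We may therefore fix $j$ and $c>0$ such that $\rho_j\geq c$ on $\{h=2T'\}$. The coefficients of $\rho_j$ take only finitely many values, and we take $c$ smaller than all of them.

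Regard the series $\rho_j$ as a convex function $\fz\to(0,\infty]$, and put $K=\{\rho_j<c\}$. Since $\rho\to0$ as $h\to\infty$, the convex set $K$ contains $C_t$ for large $t$. By Lemma~\ref{convex}, the boundary of $C_{2T'}$ lies in $\{h=2T'\}$, and $K$ does not meet that set. So for large $t$,
\begin{equation}\label{sandwich}
C_t\subset K\subset C_{2T'} .
\end{equation}

Let $C'$ be the interior of the cone $\{y\colon\chi(y)\geq0\text{ for all }\chi\in\Sigma_j\}$. By the choice of $c$ it contains $C_t$. We show that $C=C'$. For $y\in C'$ the series
\begin{equation}\label{zeta}
\sum_{\chi\in L^*,\ \chi|_{C'}\geq0}e^{-\chi(y)}
\end{equation}
converges. Also $0\notin\Sigma$, because $\rho\to0$ as $h\to\infty$. Hence every ray in $C'$ eventually lies in $K$, and so in $C$.

Let $R$ be the recession cone of $C$. We have just shown that $C'\subset R$. A positive concave function on a ray is non-decreasing, so $R$ is also the recession cone of each $C_t$. It follows that $R\subset\ol{C'}$, and that $R$ contains no line. Thus $C'$ is the interior of $R$. Since $AC=C$, we obtain $AC'=C'$, and therefore
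\[
C=\bigcup_kA^{-k}C_t\subset C' .
\]

Conversely let $y\in C'$, and choose $s>0$ with $sy\in C$. Then $h(A^ksy)\to\infty$, so $\rho_j(sA^ky)\to0$. Hence $\inf_{\chi\in\Sigma_j}\chi(A^ky)\to\infty$. For fixed $k$, the forms $\chi\circ A^k$ with $\chi\in\Sigma_j$ are distinct indices of the series \eqref{zeta}. So $\rho_j(A^ky)$ is bounded by a constant times a tail of that series, and tends to $0$. By \eqref{sandwich}, $A^ky\in C$ for large $k$. Thus $y\in C$, and $C=C'$.

Finally let $w\neq0$ and $y\in C_T$. Along the complex line $\zeta\mapsto(iy,\zeta w)$ the map $\delta$ takes the value $y-|\zeta|^2H(w,w)$. Since $\rho$ is strictly psh, $H(w,w)\neq0$. Since each term of \eqref{fourier} is psh, $\chi(H(w,w))\geq0$ for all $\chi\in\Sigma$. So $H(w,w)\in\ol{C'}$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $(X,0)$ be a germ of a normal complex space of dimension $n$. Let $f$ be a polarized orbifold covering of $(X,0)$ with factor $\lambda$. Then there are
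\begin{itemize}
\item a Siegel domain $\cD\subset\CC^n$, with Heisenberg group $N$,
\item a finitely generated discrete group $\Gamma$ of affine automorphisms of $\cD$,
\item a linear automorphism $\tau$ of $\cD$ with $\tau\Gamma\tau^{-1}\subset\Gamma$,
\item a positive $\Gamma$-invariant concave function $h$ of $y$ with $h\circ\tau=\lambda h$,
\item a totally invariant proper analytic subset $Z\ni0$ of $X$, whose components of codimension one are the divisors of weight $\infty$,
\end{itemize}
and a holomorphic map $\theta\colon\{h>T\}\to X\setminus Z$, with the following properties.
\begin{enumerate}
\item[(1)] For $t\geq T$, the map $\theta$ induces an isomorphism $\Gamma\backslash\{h>t\}\cong B_t\setminus Z$, where the sets $B_t$ form a basis of neighbourhoods of $0$. The function $-\log|\theta|$ lies between two positive multiples of $h$.
\item[(2)] $f\circ\theta=\theta\circ\tau$.
\item[(3)] The group $L=\Gamma\cap N$ is a cocompact lattice in $N$, and $[L:\tau L\tau^{-1}]=\deg f$. The linear elements of $\Gamma$ form a group $\Gamma_{\mathrm{lin}}$ normalized by $\tau$, and $L\rtimes\Gamma_{\mathrm{lin}}$ has finite index in $\Gamma$.
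\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{convex} and~\ref{cone}, the developing map identifies $\Omega$ with a Siegel domain $\cD$, the group $N$ with its Heisenberg group, and $\Omega_t$ with $\{h>t\}$. We have seen that $\Gamma$ becomes affine and $\tau$ linear. The claim about the components of $Z$ follows from $Z_0\subset Z\subset Z_1$. Parts (1) and (2) follow from Proposition~\ref{green} and Lemma~\ref{lift}. Part (3) follows from Propositions~\ref{carrier} and~\ref{levi}.
\end{proof}

If $f$ is \'etale in codimension one, then $Z$ has codimension at least two. In that case the local ring of $X$ is the ring of $\Gamma$-invariant holomorphic functions defined on $\{h>t\}$ for some $t$, and $f^*$ is composition with $\tau$.

Some consequences can be stated without reference to $\cD$.

\begin{corollary}
In the situation of Theorem~\ref{main}, the space $X\setminus Z$ has only quotient singularities near $0$. The set $B_t\setminus Z$ is the quotient of an aspherical manifold by a finite group. Every totally invariant proper analytic subgerm of $X$ is contained in $Z$.
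\end{corollary}

\begin{proof}
The set $\{h>t\}$ is diffeomorphic to $N\times C_t$, so it is contractible. By Selberg's lemma $\Gamma$ has a torsion-free normal subgroup of finite index. This gives the first two claims. The preimage under $\theta$ of a totally invariant analytic set is invariant under every $\Gamma_k$, and hence under $N$. It is empty by Proposition~\ref{heis}(1).
\end{proof}

\section{When the hypotheses are automatic}\label{auto}

Let $n\geq2$, let $\nu$ be a weight, and put $\Delta=\sum_P(1-1/\nu(P))P$. In this section we assume that $K_X+\Delta$ is $\QQ$-Cartier and that the non-klt locus of $(X,\Delta)$ is $\{0\}$. The singular locus may still have positive dimension. We use the action of $f$ on valuations, as in \cite{Fav,BdFF}.

Valuations will be divisorial and centred at $0$. Write $\cA(v)$ for the log discrepancy of $v$ with respect to $(X,\Delta)$. For non-zero $F\in\fm$, let $\ord F$ be the largest $j$ with $F\in\fm^j$. The following uniform version of Izumi's theorem is proved by the method of \cite{BFJ}.

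\begin{lemma}\label{izumi}
There is $\kappa\geq1$ such that every $v$ with $\cA(v)\leq0$ satisfies
\[
\cA(v)\geq-\kappa\,v(\fm)\qquad\text{and}\qquad v(\fm)\ord F\leq v(F)\leq\kappa\,v(\fm)\ord F
\]
for all non-zero $F\in\fm$.
\end{lemma}

\begin{proof}
Take a projective log resolution $\pi\colon Y\to X$ of $\Delta$ and $\fm$. Let $E_i$ be the components of $\pi^{-1}(0)$, and let $\cA_Y$ denote log discrepancy on $Y$. All other prime divisors on $Y$ have positive log discrepancy. So there are $\epsilon,c>0$ with
\[
\cA(v)\geq\epsilon\,\cA_Y(v)-c\,v(\fm)
\]
for all $v$. This gives the first claim. It also gives $\cA_Y(v)\leq(c/\epsilon)v(\fm)$ when $\cA(v)\leq0$.

For a point $\xi$ in the centre of $v$ on $Y$, we have $v(F)\leq\cA_Y(v)\mult_\xi\pi^*F$, see \cite[\S5]{JM}. It remains to bound this multiplicity. Write $\operatorname{div}\pi^*F=\sum a_iE_i+D'$, where $D'$ contains no $E_i$. By Izumi's theorem \cite{Rees}, $a_i=O(\ord F)$. The divisor $D'|_{E_i}$ is linearly equivalent to $-\sum_ja_jE_j|_{E_i}$. So its degree in a fixed projective embedding of $E_i$ is $O(\ord F)$. This degree bounds $\mult_\xi D'$ for every $\xi\in E_i$. The upper bound on $v(F)$ follows, and the lower bound is clear.
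\end{proof}

\begin{theorem}\label{automatic}
Let $(X,\Delta)$ be as above, and let $f$ be a finite endomorphism of degree $d\geq2$. Suppose that the divisor
\[
R_f=K_X+\Delta-f^*(K_X+\Delta)
\]
is effective, as it always is when $\Delta=0$. Then $f$ is a polarized orbifold covering with weight $\nu$. Hence $X$ and $f$ are as in Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Put $(f_*v)(F)=v(F\circ f)$. The ramification formula \cite[Proposition~5.20]{KM} gives
\begin{equation}\label{ram}
\cA(f_*v)=\cA(v)+v(R_f).
\end{equation}
Fix $v_0$ with $\cA(v_0)\leq0$ and $v_0(\fm)=1$. Let $c_k$ be the least value of $\ord(F\circ f^k)$ for $F\in\fm$. Then
\[
\log|f^k(x)|\leq c_k\log|x|+O(1).
\]
Every $v$ with $f^k_*v=v_0$ has $\cA(v)\leq0$, by \eqref{ram}. Lemma~\ref{izumi} therefore gives
\begin{equation}\label{size}
1/(\kappa c_k)\leq v(\fm)\leq1/c_k .
\end{equation}

Let $F\in\fm$. Let $\sigma_i$ be the $i$-th elementary symmetric function of the values of $F$ on the fibres of $f^k$. It is holomorphic, since $X$ is normal. The valuations in \eqref{size} are all the extensions of $v_0$ along $(f^k)^*$. So $v_0(\sigma_i)\geq i/(\kappa c_k)$, and Lemma~\ref{izumi} gives $\ord\sigma_i\geq i/(\kappa^2c_k)$. Now $|F(x)|\leq2\max_i|\sigma_i(f^k(x))|^{1/i}$. Applying this to the coordinate functions, we obtain
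\[
\log|f^k(x)|\geq\kappa^2c_k\log|x|-O(1).
\]
By \eqref{mult}, $c_k\leq d^{k/n}\leq\kappa^2c_k$. So $f$ is polarized with $\lambda=d^{1/n}$ and $a=\kappa^2$.

Choose $v_k$ with $f_*v_k=v_{k-1}$ for $k\geq1$. By \eqref{ram}, Lemma~\ref{izumi} and \eqref{size},
\[
0\geq\cA(v_0)\geq\cA(v_1)\geq\cA(v_k)\geq-\kappa/c_k .
\]
The right side tends to $0$. Hence $\cA(v_0)=\cA(v_1)=0$ and $v_1(R_f)=0$. An effective $\QQ$-Cartier divisor through $0$ has positive value at every valuation centred there. So $R_f=0$. The coefficient of $P$ in $R_f$ is $e_P/\nu(f(P))-1/\nu(P)$. Thus $f$ is an orbifold covering with weight $\nu$.
\end{proof}

\begin{remark}\label{limits}
Polarization is not automatic when the non-klt locus has positive dimension. The map $(z_1,z_2)\mapsto(z_1^2,z_2^3)$ is an orbifold covering which is not polarized. So is any product of two maps as in Theorem~\ref{main} with different factors $\lambda$. These examples are still affine on Siegel domains. We do not know whether that holds for every superattracting orbifold covering.
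\end{remark}

\end{document}
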